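\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Bending and quantum limits in large weight]{Bending and quantum limits in large weight on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first cohomology of a convex cocompact hyperbolic manifold of dimension $n\geq4$, with coefficients in the harmonic polynomials of degree $k\to\infty$. In infinite volume, we prove that for large $k$ every compactly supported class comes from bending along closed totally geodesic hypersurfaces, and that there is a spectral gap uniform in $k$. On closed manifolds we determine the quantum limits of the harmonic representatives: quantum unique ergodicity holds exactly when there is no such hypersurface. No arithmetic assumption is made.
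\end{abstract}

\maketitle

\section{Introduction}

The twisted first cohomology of a hyperbolic manifold has been known since the 1960s to be very constrained. Let $G=\SO(n,1)^0$ with $n\geq4$. By Raghunathan \cite{Rag}, a cocompact lattice $\Gamma\subset G$ has no first cohomology with coefficients in an irreducible finite-dimensional representation, unless this representation is the space $V_k$ of harmonic polynomials of degree $k$ on $\R^{n,1}$. For $V_k$, Millson \cite{Mil} constructed classes dual to totally geodesic hypersurfaces. When $k=1,2$ they are the infinitesimal conformal and projective bendings of Johnson--Millson \cite{JM}, and we call them \emph{bending classes} for every $k$.

The basic question is whether bending accounts for the cohomology. Bergeron--Millson--Moeglin \cite{BMM} proved that it does for congruence lattices of simple type, using the theta correspondence. Other arithmetic manifolds carry cohomology without containing any closed totally geodesic hypersurface \cite{LM}. For manifolds with geodesic boundary, Kerckhoff--Storm \cite{KS} proved a vanishing theorem for the adjoint representation. We know of no general answer for $V_k$ outside the arithmetic setting.

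A second question is how the harmonic representatives are distributed as $k\to\infty$. This is the weight aspect of quantum unique ergodicity. For $\mathrm{GL}_2$ it was studied by Holowinsky--Soundararajan \cite{HS} and Marshall \cite{Mar}, whose methods require Hecke eigenforms.

In this paper we answer the first question in large weight when the volume is infinite, and the second when the manifold is closed. Let $M=\Gamma\backslash\Hn$, where $\Gamma\subset G$ is torsion-free and \emph{convex cocompact}: it is discrete and acts cocompactly on a non-empty closed convex subset of $\Hn$. Closed manifolds are included. We also write $V_k$ for the associated flat bundle. An $L^2$ harmonic $1$-form with values in $V_k$ is the same as an $L^2$ \emph{trace-free Codazzi tensor} of order $m=k+1$, that is, a trace-free symmetric $m$-tensor $\phi$ such that $\nabla\phi$ is symmetric too. These tensors form the kernel of the non-negative operator
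\[
P_m:=\nabla^*\nabla-(m+n-2)
\]
on trace-free symmetric $m$-tensors.

Our closed totally geodesic hypersurfaces $\Sigma$ are immersed and may have self-intersections. We call $\Sigma$ \emph{admissible for $m$} if it is two-sided or if $m$ is even. In that case it defines a bending class in $H^1_c(M;V_{m-1})$ and a Poincar\'e series $b_{\Sigma,m}\in\ker P_m$, whose norm tends to $1$ as $m\to\infty$; see Section \ref{sec:bending}. Otherwise we put $b_{\Sigma,m}=0$.

\begin{theo}\label{th1}
Let $M$ be an oriented convex cocompact hyperbolic manifold of dimension $n\geq4$ and of infinite volume. Then $M$ has finitely many closed totally geodesic hypersurfaces, and there are $c>0$ and $m_0$ such that, for all $m\geq m_0$:
\begin{enumerate}
\item the bending classes of the hypersurfaces admissible for $m$ form a basis of the space $H^1_c(M;V_{m-1})$;
\item the corresponding tensors $b_{\Sigma,m}$ form a basis of $\ker_{L^2}P_m$, and the spectrum of $P_m$ is contained in $\{0\}\cup[c,\infty)$.
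\end{enumerate}
\end{theo}

The finiteness of the set of hypersurfaces is a known type of consequence of Ratner's theory (compare \cite{MS}); our argument gives it along the way. For the next statement, let $\mu_M$ and $\mu_\Sigma$ be the normalized volume measures of $M$ and $\Sigma$, both viewed as measures on $M$.

\begin{theo}\label{th2}
Let $M$ be a closed oriented hyperbolic manifold of dimension $n\geq4$. Let $\phi_j$ be trace-free Codazzi tensors of norm $1$ and of orders $m_j\to\infty$. Pass to a subsequence along which $p_\Sigma:=\lim|\la\phi_j,b_{\Sigma,m_j}\ra|^2$ exists for each closed totally geodesic hypersurface $\Sigma$. Then
\[
|\phi_j|^2\,d\vol\ \rightharpoonup\ \Big(1-\sum_\Sigma p_\Sigma\Big)\mu_M+\sum_\Sigma p_\Sigma\,\mu_\Sigma .
\]
Every convex combination of the $\mu_\Sigma$ is such a limit. If there are infinitely many $\Sigma$, so is every convex combination of $\mu_M$ and the $\mu_\Sigma$. In particular, all such sequences equidistribute if and only if $M$ has no closed totally geodesic hypersurface.
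\end{theo}

Both results follow from Theorem \ref{th:main} in Section \ref{sec:measures}, which also covers quasimodes. We give two applications. The first is a Lefschetz property. In the arithmetic Lefschetz theorems \cite{Ber} one restricts to all Hecke translates of a submanifold, whereas here a single hypersurface suffices.

\begin{coro}\label{cor1}
Let $M$ be as in Theorem \ref{th2} and let $S\subset M$ be an embedded closed totally geodesic hypersurface. For large $k$, the kernel of the restriction $H^1(M;V_k)\to H^1(S;V_k)$ is spanned by the bending classes of $S$ and of the finitely many closed totally geodesic hypersurfaces disjoint from $S$.
\end{coro}

The second concerns the non-tempered spectrum of the frame bundle $\Gamma\backslash G$. The non-tempered irreducible unitary representations of $G$ are Langlands quotients $J(\sigma,s)$, where $\sigma$ is a representation of $\SO(n-1)$ and $\frac{n-1}2<s\leq n-1$. For trivial $\sigma$, only finitely many occur in $L^2(\Gamma\backslash G)$, by Lax--Phillips \cite{LP}. For Zariski dense $\Gamma$, Mohammadi--Oh \cite{MO} conjectured a gap below the critical exponent, uniform in $\sigma$, and this was proved by Kelmer--Khalil--Sarkar \cite{KKS}. We determine when the spectrum accumulates at $s=n-2$, the largest value allowed for non-trivial $\sigma$.

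\begin{coro}\label{cor2}
Let $M$ be as in Theorem \ref{th1}. There is $\eps>0$ such that $L^2(\Gamma\backslash G)$ contains only finitely many subrepresentations $J(\sigma,s)$ with $s>n-2-\eps$ and $s\neq n-2$, counted with multiplicity. It contains infinitely many with $s=n-2$ if and only if $M$ has a closed totally geodesic hypersurface.
\end{coro}

The proofs are semiclassical, with $1/m$ as the small parameter. A tensor of order $m$ is a function on the frame bundle with weight $m$ under the rotations of the first two vectors. The Codazzi equation forces the limiting measures to be invariant under the group $\SO(n-2,1)^0$ which moves the other vectors. Ratner's theorem then leaves $\mu_M$ and the totally geodesic submanifolds of codimension one and two. It does not say how many states each submanifold can carry. For this we localize in phase space and compare with the cover associated with the submanifold, where we prove a gap uniform in $m$. We find one state in codimension one and none in codimension two.

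Semiclassical measures in the weight, together with horocyclic operators, were used for frame flows of hyperbolic $3$-manifolds by Guillarmou--K\"uster \cite{GK}. Unipotent rigidity has been applied to microlocal lifts by Nelson--Venkatesh \cite{NV}, and to magnetic Laplacians at the critical energy by Charles--Lefeuvre \cite{CL}. Poincar\'e series dual to geodesic cycles were studied by Kudla--Millson \cite{KM}.

We end with what is not proved here. For closed $M$ we do not compute the dimension of $H^1(M;V_k)$, so the first question remains open for non-arithmetic lattices. The constants $c$ and $m_0$ are not effective. The argument does not apply to $n=3$, since $\SO(1,1)^0$ has no unipotent elements.

\section{Setup and notation}

Throughout, $n\geq4$, $K=\SO(n)$, and all bundles are complexified. The letter $X$ denotes an arbitrary complete oriented hyperbolic $n$-manifold.

\subsection{Symmetric tensors}
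Let $\E_m$ be the bundle of trace-free symmetric $m$-tensors. Its fibers are identified with spaces of harmonic polynomials in $y\in\R^n$. For an orthonormal frame $(e_i)$ we write $\phi_i=\phi(e_i,\cdot,\dots,\cdot)$, and we view $\phi$ as a $1$-form with values in $\E_{m-1}$. Put $\dv\phi=\sum_i(\nabla_i\phi)_i$ and
\[
q(\phi):=\|d^\nabla\phi\|^2+\|\dv\phi\|^2 .
\]
The conformal weight operator on $T^*X\otimes\E_m$ is
\[
(B\xi)_i:=\sum_j(y_j\partial_i-y_i\partial_j)\xi_j .
\]
It is self-adjoint, with eigenvalues $m$, $-1$ and $-(m+n-2)$; see for instance \cite{CGH}. We denote the eigenprojections by $\pi_+,\pi_0,\pi_-$. The range of $\pi_+$ is $\E_{m+1}$, and $\pi_-\nabla\phi=0$ if and only if $\dv\phi=0$. Pointwise,
\[
|d^\nabla\phi|^2+|\dv\phi|^2=\la(1-B/m)\nabla\phi,\nabla\phi\ra .
\]
In curvature $-1$, the Ricci identity gives $\sum_i([\nabla_i,\nabla_j]\phi)_i=-(m+n-2)\phi_j$. Integrating by parts, we obtain for $\phi$ in the Sobolev space $H^1$
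\begin{equation}\label{eq:q}
\begin{split}
q(\phi)&=\|\nabla\phi\|^2-(m+n-2)\|\phi\|^2\\
&=\big(1+\tfrac1m\big)\|\pi_0\nabla\phi\|^2+\big(2+\tfrac{n-2}m\big)\|\pi_-\nabla\phi\|^2 .
\end{split}
\end{equation}
So $q$ is the quadratic form of $P_m$. This operator is essentially self-adjoint, and its kernel consists of the $L^2$ trace-free Codazzi tensors.

On $\E_m$ one has $\nabla^*\nabla=m(m+n-2)-\Omega$, where $\Omega$ is the Casimir operator of $G$. Since $\Omega$ commutes with invariant differential operators,
\begin{equation}\label{eq:intertwine}
(P_{m-1}+2m+n-4)\dv=\dv P_m .
\end{equation}

\subsection{Bending tensors}\label{sec:bending}Let $M=\Gamma\backslash\Hn$ be convex cocompact. Let $L\subset\Hn$ be a totally geodesic subspace and $\Lambda$ its stabilizer in $\Gamma$. If $\Sigma:=\Lambda\backslash L$ is compact, we call it a closed totally geodesic submanifold of $M$, and we put $X_\Sigma:=\Lambda\backslash\Hn$. There are countably many $\Sigma$, and $\Sigma\to M$ is injective off a null set. A tilde denotes the lift from $M$ to $X_\Sigma$.

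Assume now that $L$ is a hyperplane. Let $t$ be the signed distance to $L$, so that the metric is $dt^2+\cosh^2t\,g_L$. Let $H\cong\SO(n-1,1)^0$ be the subgroup of $G$ preserving $t$. Then $\Sigma$ is two-sided if $\Lambda\subset H$; otherwise $\Lambda\cap H$ has index $2$ in $\Lambda$.

Let $Z_m$ be the trace-free part of $dt^{\otimes m}$, normalized to unit length. The $H$-invariant sections of $\E_m$ are the $u(t)Z_m$. With $a:=m+n-2$ we have $|\nabla Z_m|^2=ma\tanh^2t$, and
\[
P_m(uZ_m)=\big(-u''-(n-1)\tanh t\;u'+a(m\tanh^2t-1)u\big)Z_m .
\]
This vanishes for $u=\cosh^{-a}t$. Hence
\[
b:=c_m\cosh^{-a}t\;Z_m
\]
is an $L^2$ trace-free Codazzi tensor on $(\Lambda\cap H)\backslash\Hn$. Elements of $\Lambda\setminus H$ multiply it by $(-1)^m$, so it descends to $X_\Sigma$ exactly when $\Sigma$ is admissible. We then normalize it by $\|b\|_{L^2(X_\Sigma)}=1$, which gives $c_m\asymp m^{1/4}$, and we define
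\[
b_{\Sigma,m}:=\sum_{\gamma\in\Lambda\backslash\Gamma}\gamma^*b .
\]
In the non-admissible case, the symbol $b$ on $X_\Sigma$ stands for $0$. Since $|dt\wedge b|^2+|\iota_{\partial_t}b|^2=|b|^2$, for every function $v(t)$ we have
\begin{equation}\label{eq:ground}
|d^\nabla(vb)|^2+|\dv(vb)|^2=|v'|^2|b|^2 .
\end{equation}
In particular the $H$-invariant trace-free Codazzi tensors are the multiples of $b$.

\begin{lemma}\label{lem:series}
For $m\geq2$, the series $b_{\Sigma,m}$ converges to an element of $\ker_{L^2}P_m$, and $\la\phi,b_{\Sigma,m}\ra=\int_{X_\Sigma}\la\tilde\phi,b\ra$ for all $\phi\in L^2$. As $m\to\infty$ through admissible values,
\begin{equation}\label{eq:gram}
\la b_{\Sigma,m},b_{\Sigma',m}\ra\to\delta_{\Sigma\Sigma'},\qquad
\sup_{\|\phi\|=1}\int_{X_\Sigma\cap\{|t|\geq1\}}|\tilde\phi|\,|b|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $o\in L$. A translate $\gamma L$ at distance at most $R$ from a point $x$ contains a point of $\Gamma o$ at distance at most $R+C$ from $x$. By comparing volumes, there are at most $Ce^{(n-1)R}$ such translates, uniformly in $x$. The same number bounds the multiplicity of the map $X_\Sigma\cap\{|t|\leq R\}\to M$.

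As $a\geq n$, the series converges locally uniformly and $\sum_\gamma|\gamma^*b|\leq Cc_m$. By ellipticity it converges with all derivatives. Since $b\in L^1(X_\Sigma)$, unfolding shows that $b_{\Sigma,m}\in L^2$ and gives the formula for $\la\phi,b_{\Sigma,m}\ra$. For $\|\phi\|=1$, the integral of $|\tilde\phi||b|$ over $\{R\leq|t|\leq R+1\}$ is at most $Cc_me^{(n-1)R}\cosh^{-a}R$. Summing over $R\geq1$ gives the second limit.

For the first limit, unfold the scalar product into a sum over the translates $L'$ of the hyperplane of $\Sigma'$, integrated over a fundamental domain of $\Lambda$. By the same count, we may restrict to $|t|\leq1$ and to finitely many $L'$, with an error $o(1)$. The term $L'=L$, if present, tends to $1$. For $L'\neq L$, the squared norms of the two factors converge to measures carried by $L$ and $L'$ which give no mass to $L\cap L'$. A small neighborhood of $L\cap L'$ therefore contributes little, by Cauchy--Schwarz. Outside it, one of the two factors is exponentially small.
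\end{proof}

\subsection{Cohomology}
Let $\nu\in\R^{n,1}$ be a unit normal to $L$, and let $v_L\in V_k$ be the harmonic part of the polynomial $\la\cdot,\nu\ra^k$. Choose $\eta\in C_c^\infty(\R)$ with integral $1$, even if $\Sigma$ is one-sided. When $\Sigma$ is admissible for $k+1$, the closed form $\eta(t)\,dt\otimes v_L$ descends to $X_\Sigma$. Its pushforward to $M$ represents the \emph{bending class} of $\Sigma$, which does not depend on $\eta$.

\begin{lemma}\label{lem:hodge}
Let $k\geq1$. Harmonic projection defines an injective map
\[
H^1_c(M;V_k)\to\ker_{L^2}P_{k+1}.
\]
It sends the bending class of $\Sigma$ to a non-zero constant times $b_{\Sigma,k+1}$.
\end{lemma}

\begin{proof}
As a metric bundle, $V_k=\bigoplus_{j\leq k}\E_j$. The flat connection is $\nabla+\sum_ie^i\otimes S_i$, where the boosts $S_i$ are self-adjoint. By Matsushima--Murakami \cite{MM}, the Hodge Laplacian is the sum of the Laplacian of $d^\nabla$ and a non-negative algebraic operator $A$. On $0$-forms $A=\sum_lS_l^2$, and on $1$-forms
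\[
(A\alpha)_i=\sum_l\big(S_l^2\alpha_i+[S_i,S_l]\alpha_l\big).
\]
On $\E_j$, the Casimir operator gives $\sum_lS_l^2=k(k+n-1)-j(j+n-2)\geq k$, and $[S_i,S_l]=y_i\partial_l-y_l\partial_i$. So on $T^*M\otimes\E_j$,
\[
A=k(k+n-1)-j(j+n-2)-B .
\]
Thus $\ker A=\E_{k+1}\subset T^*M\otimes\E_k$, and the $L^2$ harmonic $1$-forms are the elements of $\ker P_{k+1}$. Also $d$ has closed range on $0$-forms. A closed compactly supported form is therefore $\alpha=h+d\beta$, with $h\in\ker P_{k+1}$ and $\beta\in L^2$.

Suppose that $h=0$. Then $\beta$ is flat outside a compact set. Each end of $M$ contains a half-space of $\Hn$, on which $\beta$ is a constant polynomial $v\in V_k$. The $\E_0$-component of $v$ at a point $x$ of the hyperboloid is a multiple of $v(x)$. A non-zero harmonic polynomial does not vanish on an open subset of the light cone, so it is not square integrable on a half-space. Hence $\beta$ has compact support, and the map is injective.

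Finally, let $\phi\in\ker P_{k+1}$ and average its lift over $(\Lambda\cap H)\backslash H$. The result is an $H$-invariant Codazzi tensor $\lambda b$. Thus $\la\phi,b_{\Sigma,k+1}\ra=\lambda$, while the pairing of $\phi$ with the bending form is $\lambda\la b,\eta\,dt\otimes v_L\ra$. At $t=0$ the $\E_{k+1}$-component of $dt\otimes v_L$ is a non-zero multiple of $Z_{k+1}$. So $\la b,\eta\,dt\otimes v_L\ra\neq0$ if $\eta\geq0$ has small support.
\end{proof}

\section{Spectral estimates uniform in the order}

\subsection{Estimates at infinity}
We use the method of Donnelly--Xavier \cite{DX}. Let $Y$ be a real Lipschitz vector field with $|Y|\leq1$. Integrate the divergence of $|\phi|^2Y-2\sum_i\re\la\phi_i,\iota_Y\phi\ra e_i$. The terms containing $\nabla\phi$ are $2\re\la d^\nabla\phi,Y\wedge\phi\ra-2\re\la\dv\phi,\iota_Y\phi\ra$, and $|Y\wedge\phi|^2+|\iota_Y\phi|^2\leq|\phi|^2$. Hence
\begin{equation}\label{eq:DX}
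\int\Big(|\phi|^2\dv Y-2\sum_{i,j}\nabla_iY_j\re\la\phi_i,\phi_j\ra\Big)\leq2\,q(\phi)^{1/2}\|\phi\| .
\end{equation}

\begin{lemma}\label{lem:infinity}
On $\Hn$ one has $P_m\geq\kappa:=(n-3)^2/4$. If $M$ has infinite volume and $\rho$ is the distance to its compact convex core, there is $R_0$, independent of $m$, such that $q(\phi)\geq\|\phi\|^2/16$ for $\phi$ supported in $\{\rho\geq R_0\}$. Consequently, for all $\phi\in H^1$ and $R\geq R_0$,
\begin{equation}\label{eq:tight}
\|\phi\|_{L^2(\rho\geq2R)}\leq4q(\phi)^{1/2}+4R^{-1}\|\phi\| .
\end{equation}
\end{lemma}

\begin{proof}
If $Y$ is the gradient of a Busemann function, the left side of \eqref{eq:DX} is at least $(n-3)\|\phi\|^2$. For $Y=\nabla\rho$, the eigenvalues of $\nabla Y$ on $Y^\perp$ lie almost everywhere in $[\tanh\rho,\coth\rho]$. The integrand is then at least $((n-1)\tanh\rho-2\coth\rho)|\phi|^2$, which is at least $\frac12|\phi|^2$ for large $\rho$. Applying this to $\chi\phi$, where $\chi$ increases linearly from $0$ at $\rho=R$ to $1$ at $\rho=2R$, gives \eqref{eq:tight}.
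\end{proof}

\begin{lemma}\label{lem:green}
Let $\re z<\kappa$ and $\frac{n-1}2<s<s(z):=\frac{n-1}2+\sqrt{\kappa-\re z}$. The kernel $R_z$ of $(P_m-z)^{-1}$ on $\Hn$ satisfies
\[
|R_z(x,y)|\leq Ce^{-s\,d(x,y)}\qquad\text{for }d(x,y)\geq1,
\]
where $C$ depends on $m$ and $s$ and is locally uniform in $z$.
\end{lemma}

\begin{proof}
This is an Agmon estimate. Fix $y$ and put $r=d(\cdot,y)$. Multiply a column of $R_z(\cdot,y)$ by a cutoff which vanishes near $r=0$ and equals $1$ for $r\geq\frac14$. This gives $u\in H^1$ such that $f=(P_m-z)u$ is smooth and compactly supported. With $\beta=s-\frac{n-1}2$ and $w=\min(\beta r,N)$,
\[
\re\la f,e^{2w}u\ra=q(e^wu)-\big\||dw|e^wu\big\|^2-\re z\,\|e^wu\|^2\geq(\kappa-\beta^2-\re z)\|e^wu\|^2 .
\]
Letting $N\to\infty$ gives $e^{\beta r}u\in L^2$. The Hilbert--Schmidt norm of $R_z(x,y)$ depends only on $r$. Its squared integral over a ball of radius $\frac12$ at distance $r$ from $y$ is therefore $O(e^{-(n-1)r-2\beta r})$. Interior elliptic estimates give the claim.
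\end{proof}

The constant $C$ is not uniform in $m$. Only the exponent will matter, and we note that $s(0)=n-2$.

\subsection{The cover associated with a submanifold}

\begin{prop}\label{prop:model}
Let $\Sigma\subset M$ be a closed totally geodesic submanifold of codimension $1$ or $2$. In codimension $2$ put $b=0$. There is $c_\Sigma>0$ such that for all $m\geq2$ and all $F\in H^1(X_\Sigma;\E_m)$,
\[
q(F)\geq c_\Sigma\,\|F-\la F,b\ra b\|^2 .
\]
\end{prop}

\begin{proof}
For $F$ smooth and compactly supported, put $g_F(z)=\la(P_m-z)^{-1}F,F\ra$. If $g_F$ extends holomorphically to $\{\re z<c\}$, then by Stieltjes inversion the spectral measure of $F$ does not charge $[0,c)$. When $\re z$ is very negative, $g_F$ is obtained by summing $R_z$ over $\Lambda$. We split $R_z$ into a part supported in $\{d\leq2\}$ and a part $R'_z$ supported in $\{d\geq1\}$. The first contributes a function holomorphic in $\{\re z<\kappa\}$, so only $R'_z$ has to be considered.

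\emph{Codimension two.} Here $\Lambda$ acts cocompactly on $\mathbb H^{n-2}$, so its orbits have $O(e^{(n-3)R})$ points in balls of radius $R$. By Lemma \ref{lem:green}, the sum over $\Lambda$ converges and is holomorphic wherever $s(z)>n-3$. This region contains a half-plane $\{\re z<c\}$ with $c>0$ independent of $m$ and $F$. Hence $P_m\geq c$.

\emph{Codimension one.} By passing to a double cover we may assume that $\Lambda\subset H$. Indeed, in the non-admissible case the sections lifted from $X_\Sigma$ are orthogonal to $\cosh^{-a}t\,Z_m$. View sections as $K$-equivariant functions on $\Lambda\backslash G$. Let $a_t\in G$ be the translations along a geodesic normal to $L$, and put $F_t(h)=F(ha_t)$ for $h\in\Lambda\backslash H$. Averaging over $\Lambda\backslash H$ is an orthogonal projection which commutes with $P_m$. So we may treat its range and its kernel separately.

Suppose first that $F=v(t)b$. By \eqref{eq:ground}, $q(F)=\int|v'|^2w\,dt$, where $w$ is a constant times $\cosh^{-(2m+n-3)}t$. Since $\cosh(t+u)\geq\cosh t\cosh u$ for $t,u\geq0$, we have $\int_t^\infty w\leq\frac\pi2w(t)$ for $t\geq0$. Integration by parts on each half-line gives
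\[
\int|v-v(0)|^2w\leq\pi\int|v-v(0)|\,|v'|\,w .
\]
Thus $q(F)\geq\pi^{-2}\|F-v(0)b\|^2\geq\pi^{-2}\|F-\la F,b\ra b\|^2$.

Suppose next that $F$ is smooth and compactly supported, and that each $F_t$ has mean zero. Such sections are dense in the kernel of the projection. Regard $R'_z$ as a matrix-valued function on $G$. Its contribution to $g_F(z)$ is a constant times
\begin{equation}\label{eq:unfold}
\int_{\R^2}\int_H\big\la R'_z(a_{-t}ha_{t'})F_{t'}(\cdot\,h),F_t\big\ra_{L^2(\Lambda\backslash H)}\,(\cosh t\cosh t')^{n-1}\,dh\,dt\,dt' .
\end{equation}
We now use the exponential mixing of the frame flow of $\Sigma$ \cite{Moo}: there are $\eps>0$ and $\ell$, depending only on $\Lambda$, such that
\[
|\la u(\cdot\,h),u'\ra|\leq Ce^{-\eps|h|}\|u\|_{C^\ell}\|u'\|_{C^\ell}
\]
for all scalar functions $u,u'$ of mean zero on $\Lambda\backslash H$. Here $|h|=d(o,ho)$. The ball $\{|h|\leq R\}$ has Haar measure $O(e^{(n-2)R})$, and $t,t'$ remain bounded in \eqref{eq:unfold}. So \eqref{eq:unfold} converges and is holomorphic wherever $s(z)+\eps>n-2$. Since $s(0)=n-2$, this region contains $\{\re z<c\}$ for some $c>0$ depending only on $\eps$ and $n$. Hence $P_m\geq c$ on the kernel of the projection.
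\end{proof}

\subsection{The bottom of the spectrum}
Localization will create an error of size $O(1)$ in the divergence. The next lemma shows that this error is harmless.

\begin{lemma}\label{lem:low}
Let $m\geq2$ and $F\in H^1(X;\E_m)$, and put $F'=\mathbf 1_{[0,m]}(P_m)F$. Then
\[
\|F-F'\|^2\leq q(F)/m,\qquad q(F')\leq2\|\pi_0\nabla F\|^2 .
\]
\end{lemma}

\begin{proof}
The first inequality is the spectral theorem. Since $P_{m-1}\geq0$, it follows from \eqref{eq:intertwine} that for all $N$
\[
(2m)^N\|\dv F'\|\leq\|\dv P_m^NF'\|\leq q(P_m^NF')^{1/2}\leq m^{N+1/2}\|F\| .
\]
Thus $\dv F'=0$, and so $\pi_-\nabla F'=0$. Now \eqref{eq:q} and its polarization give
\[
(1+\tfrac1m)\|\pi_0\nabla F'\|^2=q(F')=q(F',F)=(1+\tfrac1m)\la\pi_0\nabla F',\pi_0\nabla F\ra .
\]
The second inequality follows by Cauchy--Schwarz.
\end{proof}

\section{Semiclassical measures}\label{sec:measures}

We call a sequence $\phi_j\in H^1(M;\E_{m_j})$ \emph{almost Codazzi} if $\|\phi_j\|=1$, $m_j\to\infty$ and $q(\phi_j)\to0$. By \eqref{eq:q},
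\begin{equation}\label{eq:sizes}
\|\pi_0\nabla\phi_j\|+\|\pi_-\nabla\phi_j\|\to0,\qquad\|\nabla\phi_j\|=O(m_j^{1/2}).
\end{equation}
The main result of this section is the following.

\begin{theo}\label{th:main}
Let $M$ be an oriented convex cocompact hyperbolic manifold of dimension $n\geq4$. Let $\phi_j$ be almost Codazzi, and assume that $p_\Sigma=\lim|\la\phi_j,b_{\Sigma,m_j}\ra|^2$ exists for each closed totally geodesic hypersurface $\Sigma$. Then $p_0:=1-\sum_\Sigma p_\Sigma$ is non-negative, it vanishes if $M$ has infinite volume, and
\[
|\phi_j|^2d\vol\rightharpoonup p_0\,\mu_M+\sum_\Sigma p_\Sigma\,\mu_\Sigma .
\]
The first term is omitted in infinite volume.
\end{theo}

\subsection{Toeplitz operators}
Let $Q$ be the Grassmannian of oriented planes $\Pi\subset\R^n$. To a positive orthonormal basis $(e_1,e_2)$ of $\Pi$ associate the null vector $\zeta=(e_1+ie_2)/\sqrt2$. This identifies $Q$ with a complex quadric. The map $\phi\mapsto\phi(\zeta,\dots,\zeta)$ identifies the fiber of $\E_m$ with the space of holomorphic sections of $\cO(m)$ on $Q$, isometrically after scaling the measure.

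For $\chi\in C^\infty(Q)$, let $T_\chi$ be multiplication by $\chi$ followed by orthogonal projection onto this space. Vector-valued and matrix-valued symbols are quantized componentwise. We have $T_1=\mathrm{Id}$ and $|T_\chi\phi|^2\leq\la T_{|\chi|^2}\phi,\phi\ra$. We use two standard facts, due to Bordemann--Meinrenken--Schlichenmaier \cite{BMS} and Tuynman \cite{Tuy} respectively. In operator norm,
\begin{equation}\label{eq:toeplitz}
T_\chi T_{\chi'}=T_{\chi\chi'}+O(m^{-1}),\qquad
m^{-1}(y_j\partial_i-y_i\partial_j)=T_{\beta_{ij}}+O(m^{-1}),
\end{equation}
where $\beta_{ij}=\bar\zeta_i\zeta_j-\zeta_i\bar\zeta_j$. By the Banach--Steinhaus theorem, the first remainder is uniform on bounded subsets of $C^\infty(Q)$.

We denote by $\Pi^\perp$ both the orthogonal complement of $\Pi$ and the projection onto it. Then $\beta^2=1-\Pi^\perp$. The eigenvalues of $B$ give $\pi_0=1-(B/m)^2+O(m^{-1})$, so
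\begin{equation}\label{eq:pi0}
B/m=T_\beta+O(m^{-1}),\qquad\pi_0=T_{\Pi^\perp}+O(m^{-1}).
\end{equation}

Let $\Q X\to X$ be the bundle of oriented tangent planes. It is the quotient of the frame bundle by $K_0=\SO(2)\times\SO(n-2)$. A function $\chi\in C_c^\infty(\Q X)$ defines an endomorphism $T_\chi$ of $\E_m$. The construction is $K$-equivariant, so
\begin{equation}\label{eq:leibniz}
\nabla(T_\chi\phi)=T_{\nabla\chi}\phi+T_\chi\nabla\phi ,
\end{equation}
where $\nabla\chi$ is the horizontal gradient.

Each $\phi_j$ defines a probability measure $\chi\mapsto\la T_\chi\phi_j,\phi_j\ra$ on $\Q M$, which projects to $|\phi_j|^2d\vol$. By \eqref{eq:tight} these measures are tight. From now on we pass to a subsequence along which they converge to a probability measure $\mu$, and we drop the index $j$. It suffices to prove Theorem \ref{th:main} along every such subsequence.

\subsection{Invariance and support}
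Let $H_1,\dots,H_n$ be the standard horizontal vector fields on the frame bundle $\Gamma\backslash G$. The fields $H_3,\dots,H_n$ generate the right action of a subgroup $W\cong\SO(n-2,1)^0$. Let $\hat\mu$ be the $K_0$-invariant lift of $\mu$ to $\Gamma\backslash G$.

\begin{lemma}\label{lem:inv}
The measure $\hat\mu$ is $W$-invariant.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\Gamma\backslash G)$ be real and let $i\geq3$. Averaging $fe_i$ over $K_0$ gives a symbol $Y$ on $\Q M$ with values in $\Pi^\perp$. Its horizontal divergence is the $K_0$-average of $H_if$. Integrate over $M$ the divergence of the vector field with components $\la T_{Y_l}\phi,\phi\ra$. By \eqref{eq:leibniz},
\[
\la T_{\dv Y}\phi,\phi\ra=-2\re\la\nabla\phi,T_Y\phi\ra .
\]
Since $\Pi^\perp Y=Y$, it follows from \eqref{eq:toeplitz} and \eqref{eq:pi0} that $\|(1-\pi_0)T_Y\phi\|=O(m^{-1})$. The right side is therefore $O(\|\pi_0\nabla\phi\|+m^{-1}\|\nabla\phi\|)$, which tends to $0$ by \eqref{eq:sizes}. Hence $\int H_if\,d\hat\mu=0$.
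\end{proof}

For a closed totally geodesic submanifold $\Sigma$ of codimension $1$ or $2$, define the compact submanifold
\[
\cO_\Sigma:=\{(x,\Pi)\,|\,x\in\Sigma,\ \Pi^\perp\subset T_x\Sigma\}\subset\Q X_\Sigma .
\]

\begin{lemma}\label{lem:ratner}
One has $\mu=\nu_0+\sum_\Sigma\nu_\Sigma$, where $\Sigma$ runs over the closed totally geodesic submanifolds of codimension $1$ and $2$. The measure $\nu_\Sigma\geq0$ is carried by the image of $\cO_\Sigma$ and projects to a multiple of $\mu_\Sigma$. The measure $\nu_0\geq0$ projects to a multiple of the volume of $M$, and it vanishes if this volume is infinite.
\end{lemma}

\begin{proof}
As $n\geq4$, the group $W$ is generated by unipotent one-parameter subgroups. Ratner's theorem \cite{Rat}, which is valid for every discrete $\Gamma$, says that each ergodic component of $\hat\mu$ is the $W'$-invariant probability measure on a closed orbit $\Gamma gW'$. Here $W'$ is a closed connected subgroup containing $W$. As a $W$-module,
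\[
\mathfrak g=\mathfrak w\oplus\mathfrak{so}(2)\oplus(\R^{n-2,1}\otimes\R^2).
\]
The Lie algebra of $W'$ is therefore the sum of $\mathfrak w$, a subspace of $\mathfrak{so}(2)$, and $\R^{n-2,1}\otimes U$ for some subspace $U\subset\R^2$. If $U=0$, then $W'$ is $W$ or $W\times\SO(2)$. If $\dim U=1$, then $W'\cong\SO(n-1,1)^0$. If $U=\R^2$, then $W'=G$.

In each case $W'$ acts transitively, with compact stabilizers, on a totally geodesic subspace of dimension $n-2+\dim U$. Let $L$ be the translate of this subspace by $g$. The frames in $gW'$ are based on $L$, and their vectors $e_3,\dots,e_n$ are tangent to $L$. The stabilizer of $L$ in $\Gamma$ acts on $L$ with finite covolume. It has no parabolic elements, so it acts cocompactly. We conclude by grouping the ergodic components according to the countably many possible $L$ modulo $\Gamma$.
\end{proof}

\subsection{The mass of a totally geodesic submanifold}
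Let $\tilde\mu$ be the lift of $\mu$ to $\Q X_\Sigma$. It is a locally finite measure.

\begin{prop}\label{prop:mass}
If $\Sigma$ has codimension $2$, then $\tilde\mu(\cO_\Sigma)=0$. If $\Sigma$ has codimension $1$, then $\tilde\mu(\cO_\Sigma)=\lim|\la\phi,b_{\Sigma,m}\ra|^2$.
\end{prop}

\begin{proof}
Fix a smooth metric on $\Q X_\Sigma$ and let $\delta$ be the squared distance to $\cO_\Sigma$. Since $\Sigma$ is totally geodesic, the horizontal lifts of vectors in $\Pi^\perp$ are tangent to $\cO_\Sigma$ along $\cO_\Sigma$. Hence $|\Pi^\perp\nabla\delta|\leq C\delta$ near $\cO_\Sigma$. For small $r>0$ put $\chi=\chi_0(\delta/r^2)$, where $\chi_0\in C_c^\infty((-1,1);[0,1])$ equals $1$ near $0$. Then
\[
|\Pi^\perp\nabla\chi|\leq C
\]
with $C$ independent of $r$, although the full gradient has size $1/r$. Moreover,
\[
\omega(r):=\tilde\mu(\{0<\delta\leq r^2\})\to0\qquad\text{as }r\to0 .
\]

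Keep $r$ fixed and let $F:=T_\chi\tilde\phi$, a compactly supported section on $X_\Sigma$. By \eqref{eq:toeplitz},
\begin{equation}\label{eq:normF}
\|F\|^2\to\int\chi^2\,d\tilde\mu=\tilde\mu(\cO_\Sigma)+O(\omega(r)).
\end{equation}
From \eqref{eq:sizes}--\eqref{eq:leibniz} we get, in $L^2$,
\begin{align*}
\pi_0\nabla F&=T_{\Pi^\perp\nabla\chi}\tilde\phi+T_\chi\pi_0\nabla\tilde\phi+O_r(m^{-1/2}),\\
(1-B/m)\nabla F&=(1-B/m)T_{\nabla\chi}\tilde\phi+T_\chi(1-B/m)\nabla\tilde\phi+O_r(m^{-1/2}).
\end{align*}
The first line gives $\limsup\|\pi_0\nabla F\|^2\leq C\omega(r)$. The second gives $q(F)=O_r(1)$, because the non-zero eigenvalues of $1-B/m$ are at least $1$. By Lemma \ref{lem:low}, there is $F'$ with $\|F-F'\|\to0$ and $\limsup q(F')\leq C\omega(r)$. Applying Proposition \ref{prop:model} to $F'$, we obtain
\begin{equation}\label{eq:close}
\limsup\|F-\la F,b\ra b\|^2\leq C\omega(r),
\end{equation}
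with $C$ independent of $r$. In codimension $2$ we have $b=0$, and \eqref{eq:normF} and \eqref{eq:close} give the claim as $r\to0$.

In codimension $1$, they show that every limit point of $|\la F,b\ra|^2$ is $\tilde\mu(\cO_\Sigma)+O(\omega(r))$. When $\Sigma$ is admissible, the measure on $\Q X_\Sigma$ defined by $b$ has density proportional to $\cosh^{-2a}t\,|dt(\zeta)|^{2m}$. This measure concentrates on $\{t=0,\ \partial_t\in\Pi\}=\cO_\Sigma$, so $\|T_\chi b-b\|\to0$. The norm of $\tilde\phi$ on $\{|t|\leq1\}$ is bounded, and the rest of $X_\Sigma$ is controlled by \eqref{eq:gram}. Therefore
\[
\la F,b\ra=\la\tilde\phi,T_\chi b\ra=\int_{X_\Sigma}\la\tilde\phi,b\ra+o(1)=\la\phi,b_{\Sigma,m}\ra+o(1).
\]
This also holds when $b=0$. Letting $r\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{prop:mass}, the terms of codimension $2$ in Lemma \ref{lem:ratner} vanish. Let $\Sigma$ be a hypersurface. Its image in $M$ is null for the volume and for $\mu_{\Sigma'}$ when $\Sigma'\neq\Sigma$, and its self-intersection locus is null for $\mu_\Sigma$. So the total mass of $\nu_\Sigma$ is $\tilde\mu(\cO_\Sigma)=p_\Sigma$. As $\mu$ is a probability measure, $\nu_0$ has mass $p_0$. Projecting to $M$ gives the result.
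\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{th2}]
The convergence is a case of Theorem \ref{th:main}. To construct the limits, enumerate the hypersurfaces $\Sigma_1,\Sigma_2,\dots$, and suppose first that there are infinitely many. Let $p_0,p_1,\dots\geq0$ have sum $1$. By \eqref{eq:gram}, we can choose even $m_j\to\infty$ such that the Gram matrix of $(b_{\Sigma_i,m_j})_{i\leq j+1}$ is within $1/j$ of the identity in operator norm. After normalization, the tensors
\begin{equation}\label{eq:realize}
\sum_{i\leq j}\sqrt{p_i}\;b_{\Sigma_i,m_j}+\sqrt{p_0}\;b_{\Sigma_{j+1},m_j}
\end{equation}
have $p_{\Sigma_i}=p_i$ for all $i\geq1$. If there are finitely many hypersurfaces, take $p_0=0$ and sum over all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
If there were infinitely many hypersurfaces, \eqref{eq:realize} with $p_0=1$ would contradict Theorem \ref{th:main}. Let $\mathcal B_m\subset\ker P_m$ be the span of the $b_{\Sigma,m}$. By \eqref{eq:gram}, those with $\Sigma$ admissible are linearly independent for large $m$.

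We claim that there is $c>0$ with $q\geq c\|\cdot\|^2$ on $\mathcal B_m^\perp$ for all large $m$. Otherwise there would be an almost Codazzi sequence with $p_\Sigma=0$ for all $\Sigma$, again contradicting Theorem \ref{th:main}. This proves (2). The injective map of Lemma \ref{lem:hodge} now sends the bending classes to a basis of $\ker P_m$, which proves (1).
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor1}]
Cut $M$ along $S$ to obtain a compact manifold $N$ with totally geodesic boundary. Attaching funnels to $\partial N$ gives a manifold $M'$ whose components are convex cocompact of infinite volume, and
\[
H^1(M,S;V_k)=H^1(N,\partial N;V_k)=H^1_c(M';V_k).
\]
The kernel of the restriction is the image of this space in $H^1(M;V_k)$. A closed totally geodesic hypersurface of $M'$ lies in the convex core $N$. It is either a component of $\partial N$ or disjoint from $\partial N$. Its bending class can be represented by a form supported in the interior of $N$. The image of this class in $H^1(M;V_k)$ is a multiple of the bending class of the corresponding hypersurface of $M$, or is zero if that hypersurface is not admissible. Theorem \ref{th1} now gives the claim.
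\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use the following facts on the unitary dual; see \cite{KnS} and \cite[Chapter VI]{BW}. If $J(\sigma,s)$ is unitary and the highest weight of $\sigma$ has $r$ non-zero entries, then $s\leq n-1-r$. If $r=1$, then $\sigma=\sigma_m$ is the space of harmonic polynomials of some degree $m\geq1$. In this case $J(\sigma_m,s)$ contains the $K$-type of $\E_m$, on which $\nabla^*\nabla=m+s(n-1-s)$, that is,
\[
P_m=(s-1)(n-2-s).
\]
Moreover, $J(\sigma_m,n-2)$ is the only irreducible unitary representation with non-zero first $(\mathfrak g,K)$-cohomology with coefficients in $V_{m-1}$. Its multiplicity in $L^2(\Gamma\backslash G)$ is $\dim\ker P_m$.

Choose $\eps<\frac12$ so small that $(s-1)(n-2-s)<\min(c,\frac1{32})$ for $s>n-2-\eps$. Then the case $r\geq2$ does not occur, and the case $r=0$ is covered by \cite{LP}. For each $m<m_0$, the spectrum of $P_m$ below $\frac1{16}$ is discrete by Lemma \ref{lem:infinity}, so these $m$ contribute finitely many representations. For $m\geq m_0$, Theorem \ref{th1} allows only $s=n-2$. The multiplicity is then the number of hypersurfaces admissible for $m$.
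\end{proof}

\end{document}
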